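# Conformal classes on four-manifolds without constant Q-curvature or constant T-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Djadli and Malchiodi proved that a closed four-manifold has a conformal metric of constant Q-curvature if the kernel of its Paneitz operator consists of constants and its total Q-curvature is not a positive integer multiple of $8\pi^2$. We show that the conclusion fails at every excluded value of the total curvature, even with trivial kernel. We also show that it fails at every real value if the kernel hypothesis is dropped. Finally, we construct counterexamples to the constant T-curvature problem at every resonant value.

## 1. Introduction

Manifolds are connected and metrics are smooth. On a four-manifold, the Paneitz operator and the Q-curvature are
$$P_gu=\Delta^2u-\operatorname{div}(A_g\,du),\qquad A_g=\tfrac23Rg-2\operatorname{Ric},\qquad Q_g=-\tfrac1{12}\big(\Delta R-R^2+3|\operatorname{Ric}|^2\big).$$
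For $\tilde g=e^{2u}g$ one has $P_{\tilde g}=e^{-4u}P_g$ and $P_gu+2Q_g=2Q_{\tilde g}e^{4u}$. On a closed manifold, $\ker P$ and $\kappa=\int Q$ are therefore conformal invariants.

If there is a boundary, the Chang–Qing operator and curvature [CQ] satisfy $P^3_gu+T_g=T_{\tilde g}e^{3u}$. In that case $\kappa=\int Q+\oint T$, and $\ker P$ refers to the boundary conditions $\partial_nu=P^3u=0$.

The two basic uniformization questions are the following.

**(Q)** Does every closed four-manifold have a conformal metric of constant Q-curvature?

**(T)** Does every compact four-manifold with boundary have a conformal metric with $Q=0$, constant $T$ and minimal boundary?

### Previous results

Chang and Yang [CY] solved (Q) when $P\ge0$, $\ker P=\mathbb R$ and $\kappa<8\pi^2$. Djadli and Malchiodi [DM] solved it when $\ker P=\mathbb R$ and $\kappa\notin8\pi^2\mathbb N$, where $\mathbb N=\{1,2,\dots\}$. Ndiaye [N1], extending [CQ], solved (T) when $\ker P=\mathbb R$ and $\kappa\notin4\pi^2\mathbb N$.

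At the excluded, or *resonant*, values, existence is known under additional sign or index conditions involving the Green function. See [LLL, N2, N4, AN] for (Q) and [N3] for (T). These works leave open whether any additional condition is needed.

A nontrivial kernel gives obstructions to prescribing $Q$ [Go, CGJP], but I know of no earlier four-dimensional example in which constants are obstructed. For the different equation arising in dimensions at least five, counterexamples are known; see the discussion in [Ha].

### New results

**Theorem A.** For every $k\in\mathbb N$ there is a closed Riemannian four-manifold $(M,g)$ with $\ker P_g=\mathbb R$ and $\kappa=8\pi^2k$ that has no conformal metric of constant Q-curvature. The same holds for every metric sufficiently $C^\infty$-close to $g$ with the same $\kappa$.

**Theorem B.** For every $k\in\mathbb N$ there is a compact Riemannian four-manifold with $\ker P=\mathbb R$ and $\kappa=4\pi^2k$ that has no conformal metric with $Q=0$, constant $T$ and minimal boundary. Its boundary is a totally geodesic round $S^3$.

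**Theorem C.** For every real number $\kappa$ there is a closed Riemannian four-manifold with total Q-curvature $\kappa$ and $\dim\ker P=2$ on which the Q-curvature of every conformal metric changes sign.

Thus (Q) and (T) both have negative answers. No value of $\kappa$ can be added to the theorems of [DM] and [N1], and the kernel hypothesis of [DM] cannot be removed for any $\kappa$.

### Method

Both problems are mean field equations for a measure of mass $k$ in a potential $V$. If $V$ has a very sharp peak, a solution must split into $k$ bubbles of mass nearly one. A bubble at the peak has a mass deficit that dominates all other errors. If every balanced configuration away from the peak has a mass excess, the total mass can never equal $k$ (§2).

We realize such potentials by corrugating the metric, which lowers $Q$ and barely changes $P$ (§3). The mass excess comes from large, nearly hyperbolic manifolds for (Q) (§4), and from a steep potential well on $S^3$ for (T) (§5).

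The corrugations are modelled on those of Nash and on high-frequency gravitational waves. Lemma 1 follows ideas of Brezis–Merle [BM] and Chen–Lin [CL]. For a fixed four-dimensional metric its mass formula is known [N4, AN]. We prove it because we need varying metrics.

## 2. Mean field equations without solutions

Fix $k\in\mathbb N$ and a closed manifold $Y$ of dimension $n\in\{3,4\}$. Throughout, $\chi$ denotes a suitable cutoff function, equal to one near the origin.

A *datum* $\mathcal D=(g,G,V)$ consists of a metric $g$ with distance $d$, a function $V\in C^2(Y)$, and a kernel
$$G(x,y)=-2n\,\chi(d(x,y))\log d(x,y)+H(x,y).$$
Here $\chi$ is supported below the injectivity radius, and $y\mapsto H(\cdot,y)$ is continuous into $C^2(Y)$. We do not assume that $G$ is symmetric.

A *solution* is a measure $\mu=e^w\,dv_g$, with $w\in C^1$, such that for some constant $c$
$$w=V+\int G(\cdot,y)\,d\mu(y)+c,\qquad \mu(Y)=k.\tag{2.1}$$

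For distinct points $a_1,\dots,a_k$ put
$$U_i=V+H(\cdot,a_i)+\sum_{l\ne i}G(\cdot,a_l).$$
The configuration is an *equilibrium* if $\nabla U_i(a_i)=0$ for all $i$. Define
$$\mathcal L=\sum_i e^{2U_i(a_i)/n}\,(\Delta U_i-\gamma R)(a_i),\qquad \gamma=\frac n{6(n-1)}.$$
We call $\mathcal D$ *obstructed* if it has no solution and $\mathcal L\ne0$ at every equilibrium.

**Lemma 1.** Let $g_j$ be metrics that are bounded in $C^2$ and converge to $g$ in $C^1$. Let $B$ be a ball that is small compared with their injectivity radii. Suppose that $\mu_j=e^{w_j}dv_{g_j}$ converges weakly on $\bar B$ to a finite measure $\mu$, where $w_j\in C^1(B)$ and
$$w_j=U_j+c_j-2n\int_B\log d_j(\cdot,y)\,d\mu_j(y),\qquad U_j\to U\ \text{ in }C^1_{\rm loc}(B).\tag{2.2}$$

(a) The $c_j$ are bounded above. Every atom of $\mu$ in $B$ has mass one, and $w_j=c_j+O(1)$ locally uniformly in $B$ away from the atoms. If there is an atom in $B$, then $c_j\to-\infty$.

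(b) If $\mu=\delta_a$ with $a\in B$, then $\nabla U(a)=0$.

(c) Suppose in addition that $g_j\to g$ smoothly and $U_j\to U$ in $C^2_{\rm loc}(B)$. Then, for every ball $B'\Subset B$ containing $a$,
$$\mu_j(B')=1+C_n\,e^{2(c_j+U(a))/n}\big(\Delta U(a)-\gamma R(a)+o(1)\big),$$
where $C_n>0$ depends only on $n$.

*Proof.* For a vector field $X$ compactly supported in $B$, put $K(x,y)=(X_x+X_y)\log d_j(x,y)$. By the first variation formula, $K$ is the average of $\langle\nabla_eX,e\rangle$ along the geodesic from $x$ to $y$, where $e$ is the unit tangent. Integrating $\operatorname{div}(e^{w_j}X)$ and symmetrizing gives
$$\int(\operatorname{div}X+XU_j)\,d\mu_j=n\iint K\,d\mu_j\,d\mu_j.\tag{2.3}$$

(a) The last term in (2.2) is bounded below, so the mass bound gives $c_j\le C$.

At an atom of mass $m$, take $X=\chi(|x|/\varrho)\,x^i\partial_i$ in normal coordinates. Then $\nabla X$ is uniformly bounded and equals $I+O(|x|)$ near the atom. Also $|K|\le C\min(1,\varrho/d_j)$. Letting $j\to\infty$ and then $\varrho\to0$ in (2.3) gives $nm=nm^2$.

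A point that is not an atom has a neighbourhood of $\mu_j$-mass at most $1/4$. On a smaller neighbourhood, Jensen's inequality bounds $e^{w_j-c_j}$ in $L^{3/2}$. Then (2.2) gives $w_j=c_j+O(1)$ near that point.

Near an atom $a$ we have $\liminf(w_j-c_j)\ge-2n\log d(\cdot,a)-C$. Since $d^{-2n}$ is not integrable, Fatou's lemma forces $c_j\to-\infty$.

(b) Use (2.3) with $X(a)$ arbitrary and $\nabla^gX(a)=0$.

(c) Replace $B$ by $B'$, absorbing the rest of the integral into $U_j$. By (a), the new $U_j$ are bounded and have the same limit.

Let $\rho(z)=\rho_n(1+|z|^2)^{-n}$ be normalized to have integral one on $\mathbb R^n$. Let $a_j\to a$ be a maximum point of $w_j$. Define $\delta_j\to0$ by $e^{w_j(a_j)}=\rho_n\delta_j^{-n}$, and put
$$W_j(z)=w_j(\exp_{a_j}\delta_jz)+n\log\delta_j.$$
The densities $e^{W_j}$ are bounded and have bounded mass, so (2.2) bounds $\nabla W_j$ locally. Every subsequential limit satisfies
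$$W(z)=W(0)+2n\int_{\mathbb R^n}\log\frac{|y|}{|z-y|}\,e^{W(y)}dy,\qquad e^W\in L^1.$$
By the classification theorem ([Xu]; see also [Li] for $n=4$), $e^W$ is obtained from $\rho$ by a translation and a mass-preserving dilation. Our normalization gives $e^W=\rho$.

Given $\eta>0$, choose $\Lambda\ge1$ so that, for large $j$, the rescaled measure gives mass at least $1-\eta$ to $\{|y|\le\Lambda\}$ and at most $\eta$ to its complement. For $|z|\ge2\Lambda$, the function $\log(|y|/|z-y|)$ is at most $C-\log|z|$ on the first set. On the second it is at most $C+\log|z|+\log^+|z-y|^{-1}$. Hence (2.2) gives
$$e^{W_j(z)}\le C_\eta(1+|z|)^{-2n(1-2\eta)}.$$
Since $n\ge3$, the rescaled second moments converge, and the mass outside any fixed neighbourhood of $a$ is $o(\delta_j^2)$.

Let $b_j$ minimize $\int d_j(b,\cdot)^2d\mu_j$. Then $d_j(a_j,b_j)=o(\delta_j)$, and $\int x\,d\mu_j=0$ in normal coordinates at $b_j$. In these coordinates take $X=\chi(|x|)\,x^i\partial_i$. Near the origin,
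$$\operatorname{div}X=n-\tfrac13\operatorname{Ric}(x,x)+O(|x|^3),\qquad XU_j=x\cdot\nabla U_j(b_j)+\nabla^2U(a)(x,x)+o(|x|^2),$$
$$K(x,y)=1-\frac{\operatorname{Rm}(x,y,y,x)}{3|x-y|^2}+O(|x|^3+|y|^3).$$
Write $m_j=\mu_j(B)$. Since $\rho$ is radial, (2.3) becomes
$$n\,m_j(m_j-1)=\delta_j^2\Big(\int z_1^2\rho\Big)\big(\Delta U(a)-\gamma'R(a)+o(1)\big),$$
where $\gamma'$ depends only on $n$.

To find $\gamma'$, apply this formula to concentrating Möbius images of the normalized measure on the round $S^n$. They solve (2.1) with $k=1$, $V=0$ and $G=-2n\log(2\sin(d/2))$. Here $m_j=1-O(\delta_j^n)$ and $U=nd(\cdot,a)^2/12+O(d^4)$. Thus $\gamma'n(n-1)=n^2/6$, so $\gamma'=\gamma$.

Finally, $(m_j-1)\log\delta_j\to0$. Evaluating (2.2) at $a_j$ therefore gives $n\log\delta_j=c_j+U(a)+C_n'+o(1)$, which proves (c). ∎

**Equilibria do not collide.** For an equilibrium, (2.3) holds with $\mu=\sum\delta_{a_i}$ if we set $K(x,x)=\operatorname{div}X(x)/n$ and
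$$U=V+\int\big(G(\cdot,y)+2n\mathbf 1_B(y)\log d(\cdot,y)\big)\,d\mu(y).\tag{2.4}$$
The argument giving $nm=nm^2$ then applies to limits of equilibria. In particular, the equilibria of a datum form a compact set.

**Lemma 2 (stability).** Let $\mathcal D$ be obstructed, and let $\Omega$ be an open set containing all points of all its equilibria. Suppose that data $\mathcal D_j$ satisfy the following.

1. The $g_j$ are bounded in $C^2$. Moreover $g_j\to g$, $V_j\to V$ and $H_j(\cdot,y)\to H(\cdot,y)$ in $C^1$, uniformly in $y$.
2. On every small ball $B\Subset\Omega$, the $g_j$ converge smoothly. The functions $V_j$ and $G_j(\cdot,y)+2n\mathbf 1_B(y)\log d_j(\cdot,y)$ converge in $C^2_{\rm loc}(B)$, uniformly in $y\in Y$.

Then $\mathcal D_j$ is obstructed for large $j$.

*Proof.* By Hessian comparison, $d_j\to d$ in $C^1$ off the diagonal at small distances. Suppose that a subsequence has solutions $\mu_j\rightharpoonup\mu$. Lemma 1 applies on small balls with $\mu(\partial B)=0$, with $U_j$ given by (2.4).

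If $c_j$ is bounded along a subsequence, then $w_j$ is bounded, hence bounded in $C^1$. Its limit solves $\mathcal D$, a contradiction. Otherwise $\mu=\sum_1^k\delta_{a_i}$ is an equilibrium of $\mathcal D$, and
$$k=\mu_j(Y)=k+C_ne^{2c_j/n}(\mathcal L+o(1))+O(e^{c_j}).$$
This gives $\mathcal L=0$, again a contradiction.

Equilibria of $\mathcal D_j$ subconverge, without collision, to equilibria of $\mathcal D$. By hypothesis 2 the values of $\mathcal L$ converge, so they are nonzero for large $j$. ∎

**Lemma 3 (a sharp peak).** Fix $g$, $G$, a point $p$ and $\beta\ge1$, and write $r=d(p,\cdot)$. Suppose that $V_s\in C^2(Y)$ converges to $V_0$ in $C^2_{\rm loc}(Y\setminus\{p\})$ as $s\to0$. Suppose also that near $p$
$$V_s=-n\beta\log(s^2+r^2)+Z_s,\qquad \|Z_s\|_{C^1}=O(1),\qquad\|\nabla^2Z_s\|_\infty=o(s^{-2}).$$
If $\mathcal L>0$ at every equilibrium of $(g,G,V_0)$ in $Y\setminus\{p\}$, then $(g,G,V_s)$ is obstructed for small $s$.

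*Proof.* Suppose that there are solutions $\mu_s$ along a sequence $s\to0$. Since $\int e^{V_s}\to\infty$ and $G$ is bounded below, $c_s\to-\infty$. By Lemma 1, after passing to a subsequence,
$$\mu_s\rightharpoonup m\delta_p+\sum_{i=1}^{k-m}\delta_{a_i},$$
where $m$ is an integer and the $a_i\neq p$ are distinct. Using (2.3) with $X=\chi(r/\varrho)\,r\partial_r$ gives
$$m(1-m)=2\beta\lim_{\varrho\to0}\limsup_{s\to0}\int\chi(r/\varrho)\frac{r^2}{s^2+r^2}\,d\mu_s.\tag{2.5}$$
Hence $m\in\{0,1\}$.

*Case $m=0$.* The $a_i$ form an equilibrium for $V_0$. Since $\mathcal L>0$, Lemma 1(c) shows that small balls about them have total mass greater than $k$. This is impossible.

*Case $m=1$.* Fix a small $\varrho$, and centre all balls at $p$. By (2.5), $\mu_s(B_\varrho\setminus B_{\eta s})\to0$ for every $\eta>0$.

Rescale $B_s$ to unit size. The equation takes the form (2.2), with constants $\tilde c_s$ and with $\tilde U_s\to-n\beta\log(1+|z|^2)$ in $C^2_{\rm loc}$. Indeed, the measure outside $B_s$ contributes $o(1)$ to the rescaled derivatives. The metrics tend to the Euclidean metric and the measures tend to $\delta_0$.

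Put $t=e^{\tilde c_s}$ and choose $x_0$ with $r(x_0)=s/4$. Lemma 1 gives $t\to0$ and
$$\mu_s(B_{s/2})\le1-c\,t^{2/n},\qquad s^ne^{w_s(x_0)}\le Ct,$$
with $c>0$. In particular,
$$e^{c_s}\le Ce^{w_s(x_0)-V_s(x_0)}\le Ct\,s^{n(2\beta-1)}=o(t).$$

For $s/2\le\sigma\le\varrho/4$, consider the annuli $\mathcal A=\{\sigma\le r\le2\sigma\}$ and $\mathcal A'=\{\sigma/2\le r\le4\sigma\}$. For $x\in\mathcal A$ and all $y$,
$$G(x,y)-G(x_0,y)\le C+2n\mathbf 1_{\mathcal A'}(y)\log\frac{6\sigma}{d(x,y)}.$$
Since $\mu_s(\mathcal A')\le1/4$, Jensen's inequality gives $\mu_s(\mathcal A)\le Ct\,(s/\sigma)^{n(2\beta-1)}$. Summing dyadically, we get $\mu_s(B_{\varrho/4}\setminus B_{s/2})\le Ct$.

By Lemma 1, the mass outside $B_{\varrho/4}$ is $k-1+O(e^{2c_s/n})$. Altogether
$$k\le k-c\,t^{2/n}+Ct+o(t^{2/n})<k,$$
a contradiction. So there is no solution for small $s$.

Finally, (2.5) also holds for sequences of equilibria of $V_s$. If $m=0$, they converge to an equilibrium of $V_0$, so eventually $\mathcal L>0$. If $m=1$, one point lies at distance $o(s)$ from $p$. Its term in $\mathcal L$ tends to $-\infty$, while the other terms stay bounded. ∎

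## 3. Realizing potentials by metrics

Let $(M,g)$ be a closed four-manifold with $\ker P=\mathbb R$ and volume $|M|$. Write $P^{-1}F$ for the mean-zero solution of $Pu=F-|M|^{-1}\int F$. Put
$$G_g(\cdot,y)=64\pi^2P^{-1}\delta_y,\qquad V_g=-8P^{-1}Q_g,\qquad\mathcal D_g=(g,G_g,V_g).$$

For $r=d(\cdot,y)$ we have $\Delta\log r=2r^{-2}-\frac13\operatorname{Ric}(\partial_r,\partial_r)+O(r)$. Differentiating this expansion shows that, away from $y$, both $\Delta^2\log r$ and $\operatorname{div}(A\,d\log r)$ equal
$$r^{-2}\big(4\operatorname{Ric}(\partial_r,\partial_r)-\tfrac23R\big)+O(r^{-1}).$$
Hence
$$P(-8\log r)=64\pi^2\delta_y+O(r^{-1}),\tag{3.1}$$
uniformly for metrics in a small $C^9$-neighbourhood of a given one.

Since $W^{4,3}\subset C^2$, it follows that $\mathcal D_g$ is a datum. Moreover $H(\cdot,y)\in C^2$ depends continuously on $y$ and on $g\in C^\infty$. We also use the known fact that $H$ is symmetric and of class $C^3$ on $M\times M$ ([WZ, Lemma A.1], [AN, Lemma 2.2]).

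If $\kappa=8\pi^2k$ and $e^{2u}g$ has constant Q-curvature $\bar Q$, then $\bar Qe^{4u}dv_g/8\pi^2$ solves $\mathcal D_g$. So our aim is to make $\mathcal D_g$ obstructed.

### Corrugations

Choose finitely many locally defined functions $\theta_\alpha$ without critical points. Put $\nu_\alpha=\nabla\theta_\alpha/|\nabla\theta_\alpha|$, and choose unit vector fields $e_\alpha\perp\nu_\alpha$ and cutoffs $\chi_\alpha$. We require two properties:

- at each point, the $\nu_\alpha$ with $\chi_\alpha\ne0$ span the tangent space;
- $|d\theta_\alpha|\ne|d\theta_{\alpha'}|$ on $\operatorname{supp}\chi_\alpha\cap\operatorname{supp}\chi_{\alpha'}$ whenever $\alpha\ne\alpha'$.

Coordinate functions multiplied by rapidly increasing constants will do. Set
$$h_\alpha=\chi_\alpha(I-\nu_\alpha\otimes\nu_\alpha-3e_\alpha\otimes e_\alpha),\qquad h^\varepsilon=\sum_\alpha h_\alpha\cos(\theta_\alpha/\varepsilon).\tag{3.2}$$
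Each $h_\alpha$ is symmetric and trace-free, and $h_\alpha\nabla\theta_\alpha=0$. We write $ge^h$ for the metric $g(e^h\cdot,\cdot)$. If $h$ is trace-free, this metric has the same volume form as $g$. Let
$$q_g(u,v)=\int\Delta u\,\Delta v+A_g(du,dv)$$
be the bilinear form of $P_g$.

**Lemma 4.** Let $(M^4,g)$ be compact, and let $b$ be smooth and supported in the interior. There are metrics $g_\varepsilon$, equal to $g$ off $\operatorname{supp}b$ and with the same volume form, that have the following properties as $\varepsilon\to0$.

(a) The $g_\varepsilon$ are bounded in $C^2$ and tend to $g$ in $C^1$. The forms $q_{g_\varepsilon}$ tend to $q_g$ in norm on $H^2$, and $Q_{g_\varepsilon}\to Q_g-b^2$ in $(H^2)^*$. Moreover $\kappa(g_\varepsilon)=\kappa(g)-\int b^2$.

(b) If $M$ is closed and $\ker P_g=\mathbb R$, then $\mathcal D_{g_\varepsilon}$ converges to $(g,G_g,V_g+8P_g^{-1}b^2)$ in the sense of hypotheses 1 and 2 of Lemma 2, with $\Omega=M\setminus\operatorname{supp}b$.

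*Proof.* (a) Put
$$\tilde b=b\,\Big(32\Big/\sum_\alpha|d\theta_\alpha|^4|h_\alpha|^2\Big)^{1/2},\qquad g_{\varepsilon,t}=g\exp(t\varepsilon^2\tilde b\,h^\varepsilon).$$
These metrics are bounded in $C^2$ and tend to $g$ in $C^1$. Because the $h_\alpha$ are transverse and trace-free,
$$\operatorname{Ric}_{\varepsilon,t}=\operatorname{Ric}+\frac{t\tilde b}2\sum_\alpha|d\theta_\alpha|^2h_\alpha\cos(\theta_\alpha/\varepsilon)+O(\varepsilon),\qquad R_{\varepsilon,t}=R+O(\varepsilon).$$
The phases $\theta_\alpha$, $2\theta_\alpha$ and $\theta_\alpha\pm\theta_{\alpha'}$, for $\alpha\ne\alpha'$, have no critical points on the relevant supports. Thus, weakly-$*$ in $L^\infty$,
$$\operatorname{Ric}_{\varepsilon,t}\rightharpoonup\operatorname{Ric},\qquad|\operatorname{Ric}_{\varepsilon,t}|^2\rightharpoonup|\operatorname{Ric}|^2+4t^2b^2.$$
The Laplacians converge in norm as maps $H^2\to L^2$, and the inclusion $H^2\subset H^1$ is compact. Hence the forms converge in norm, and $Q_{\varepsilon,t}\to Q-t^2b^2$ in $(H^2)^*$, locally uniformly in $t$. The intermediate value theorem gives $t_\varepsilon\to1$ for which $\kappa$ has the required value. Put $g_\varepsilon=g_{\varepsilon,t_\varepsilon}$.

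(b) By (a), $\ker P_\varepsilon=\mathbb R$ for small $\varepsilon$, and $P_\varepsilon^{-1}\to P^{-1}$ in norm from $H^{-2}$ to $H^2$.

If $P_\varepsilon u=\Delta_\varepsilon F_0+\operatorname{div}F_1+F_2$, then uniformly in $\varepsilon$
$$\|u\|_{W^{2,8}}\le C\big(\|u\|_{H^2}+\|F_0\|_{8}+\|F_1\|_{3}+\|F_2\|_{7/4}\big).\tag{3.3}$$
Indeed, $\Delta_\varepsilon(\Delta_\varepsilon u-F_0)=\operatorname{div}(F_1+A_\varepsilon du)+F_2$ is controlled in $W^{-1,3}$. The metrics are uniformly Lipschitz, so $\Delta_\varepsilon u-F_0$ is controlled in $W^{1,3}\subset L^8$. This gives (3.3).

Since the curvature is bounded, $r=d_\varepsilon(\cdot,y)$ satisfies $\Delta_\varepsilon r=3/r+O(r)$ uniformly. Therefore
$$\Delta_\varepsilon(\chi\log r)=2\chi r^{-2}+O(1),\qquad\Delta_\varepsilon(\chi r^{-2})=-4\pi^2\delta_y+O(r^{-2}).$$
So (3.3) applies to $H_\varepsilon(\cdot,y)$, with $F_0=O(1)$, $F_1=O(r^{-1})$ and $F_2=O(r^{-2})$. It also applies to $V_{g_\varepsilon}$. Both families are thus precompact in $C^1$.

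The limit of $V_{g_\varepsilon}$ is identified by (a). If $y_\varepsilon\to y$ and $F$ is smooth, then (3.3) gives
$$\int G_\varepsilon(\cdot,y_\varepsilon)F=64\pi^2(P_\varepsilon^{-1}F)(y_\varepsilon)\to\int G(\cdot,y)F.$$
This identifies the limit of $H_\varepsilon(\cdot,y_\varepsilon)$ and proves hypothesis 1.

On $\Omega$, the operator $P_g$ annihilates both $G_\varepsilon(\cdot,y)-G(\cdot,y)$ and $V_{g_\varepsilon}-V_g-8P_g^{-1}b^2$. Interior estimates give hypothesis 2. ∎

**Proposition 5.** Let $M$ be closed with $\ker P_g=\mathbb R$. Suppose that $V$ is smooth, $(g,G_g,V)$ is obstructed, and
$$f:=Q_g-\frac{8\pi^2k}{|M|}+\frac18P_gV>0.$$
Then $M$ has a metric $g'$ with $\ker P_{g'}=\mathbb R$ and $\kappa(g')=8\pi^2k$ such that $\mathcal D_{g'}$ is obstructed.

*Proof.* The equilibria are the critical points of
$$\mathcal F=\sum_i\Big(V(a_i)+\tfrac12H(a_i,a_i)\Big)+\sum_{i<l}G(a_i,a_l).$$
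Embed $M$ in a Euclidean space. Polynomials of a fixed large degree have arbitrary differentials at any $k$ distinct points. By Sard's theorem, adding a small polynomial to $V$ makes $\mathcal F$ a Morse function. Our hypotheses persist, by Lemma 2. There are now finitely many equilibria. Let $Z\subset M$ be the finite set of their points.

Let $\chi_\varrho$ vanish within distance $\varrho$ of $Z$ and equal one beyond distance $2\varrho$. Put $b=t_\varrho\chi_\varrho\sqrt f$, where $t_\varrho=1+O(\varrho^4)$ is chosen so that
$$\int b^2=\int f=\kappa(g)-8\pi^2k.$$
Up to a constant, $V_\varrho:=V_g+8P^{-1}b^2$ equals $V+8P^{-1}(b^2-f)$. The last term is $o(1)$ in $C^2$. It is $O(\varrho^3)$ in $C^1$, because $|\nabla G|\le C/d$.

For small $\varrho$, the datum $(g,G_g,V_\varrho)$ is therefore obstructed. By nondegeneracy, its equilibria lie within $O(\varrho^3)$ of those of $V$. Their points thus lie outside $\operatorname{supp}b$. Fix such a $\varrho$ and apply Lemmas 4 and 2. ∎

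## 4. Proof of Theorem A

### 4.1 Large hyperbolic manifolds

We use the following known fact. There is a closed hyperbolic four-manifold $(N_0,g_0)$ with finite normal covers $N$ of arbitrarily large volume such that
$$\operatorname{inj}(N)\ge c\log|N|,\qquad\lambda_1(N)\ge c>0.$$
Here $\lambda_1$ is the first positive eigenvalue of $-\Delta$. Principal congruence covers associated with the form $-\sqrt2x_0^2+x_1^2+\dots+x_4^2$ have these properties. See [Mu] for the first and [BS] for the second. Constants below do not depend on the cover.

On $N$ we have $Q=3$ and $P=\Delta^2+2\Delta$. Eigenvalues of $-\Delta$ near $2$ could spoil the Green function, so we must move the corresponding eigenvalues of $P$ away from zero.

Let $E$ be the span of the eigenfunctions of $-\Delta$ with $0<\lambda\le11/5$. As in [SX],
$$J:=\dim E\le C|N|^{1-c}.\tag{4.1}$$
To see this, let $\varphi_\lambda$ be the radial eigenfunction on $\mathbb H^4$ with $\varphi_\lambda(0)=1$. For $0\le\lambda\le11/5$,
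$$\varphi_\lambda\ge\varphi_{11/5}\ge ce^{-(3/2-\nu)r},\qquad\nu=20^{-1/2}.$$
Apply Bessel's inequality to $\varphi_{11/5}$ restricted to the ball of radius $\operatorname{inj}(N)$ about $x$. For an $L^2$-orthonormal eigenbasis $\psi_i$ of $E$, the mean value property gives
$$\sum_i\psi_i(x)^2\le\Big(\int_{B_{\operatorname{inj}(N)}}\varphi_{11/5}^2\Big)^{-1}\le Ce^{-2\nu\operatorname{inj}(N)}.$$
Integrating over $N$ proves (4.1).

Construct $h^\varepsilon$ as in (3.2) on $N_0$, lift it to $N$, and put $g_\tau=g_0e^{\tau h^\varepsilon}$. For $\tau\in I_\varepsilon:=[\varepsilon^{10},2\varepsilon^{10}]$ we have $\|g_\tau-g_0\|_{C^9}=O(\varepsilon)$.

**Lemma 6.** For every sufficiently small $\varepsilon$ and every cover $N$ as above, there is $\tau\in I_\varepsilon$ such that $\ker P_{g_\tau}=\mathbb R$ and
$$\|P_{g_\tau}^{-1}F\|_{L^2(B_1(x))}\le\big(C+C_{\varepsilon,\Lambda}|N|^{-c}\big)\|F\|_{L^2}$$
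for all $x\in N$ and all $F$ supported in a ball of radius $\Lambda$. The constant $C$ is independent of $\varepsilon$ and $\Lambda$. If $\lambda_1(N)\ge2$, then also $P_{g_\tau}\ge0$.

*Proof.* Work on mean-zero functions with the norm $\|u\|=\|\Delta_{g_0}u\|_2$. It is uniformly equivalent to the $H^2$ norm, and on $E$ it controls every $H^m$ norm.

Write $q_\tau=q_{g_\tau}$. Its first three $\tau$-derivatives have norm $O(\varepsilon^{-2})$. On $E^\perp$ we have $q_0\ge1/11$, so $q_\tau\ge1/12$ there for $0\le\tau\le\varepsilon^3$.

For $u\in E$, let $\hat u\in u+E^\perp$ be $q_\tau$-orthogonal to $E^\perp$. The Schur complement $S_\tau(u,v)=q_\tau(\hat u,\hat v)$ is a form on $E$, and $\|S'''_\tau\|\le C\varepsilon^{-6}$. We claim that
$$\|S_0'\|\le C\varepsilon^9,\qquad S_0''\ge c\,\varepsilon^{-2}.\tag{4.2}$$

*First derivative.* We have $S_0'=q_0'|_E$, which is linear in $h^\varepsilon$. Repeated integration by parts in the phases gives the first bound.

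*Mixed term.* Let $u\in E$ and let $v$ be arbitrary. The operator $\Delta'=-\operatorname{div}(h^\varepsilon\nabla\,\cdot)$ has bounded coefficients, since $h_\alpha\nabla\theta_\alpha=0$. Regarding $A$ as a tensor with upper indices, we have
$$A'=-\varepsilon^{-2}\sum_\alpha|d\theta_\alpha|^2h_\alpha\cos(\theta_\alpha/\varepsilon)+\varepsilon^{-1}\sum_\alpha k_\alpha\sin(\theta_\alpha/\varepsilon)+O(1),$$
with fixed smooth tensors $k_\alpha$.

In $\int A'(du,dv)$, the second sum is bounded after one integration by parts in the phase. In the first sum, move the derivative off $v$. By transversality it does not fall on the cosine. Two integrations by parts in the phase then remove the factor $\varepsilon^{-2}$. Hence $|q_0'(u,v)|\le C\|u\|\|v\|$. Since $q_0$ is block diagonal, it follows that
$$S_0''=q_0''|_E+O(1).$$

*Second derivative.* The term $\int(\Delta_\tau u)^2$ contributes $O(\varepsilon^{-1})\|u\|^2$ to $q_0''(u,u)$. In $A''$, the terms of order $\varepsilon^{-2}$ are those in which both derivatives fall on phases. Their oscillating parts are negligible on $E$. Their nonoscillating part is a sum over $\alpha$ and can be computed with frozen coefficients.

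Consider therefore the metric $dt^2+e^{\tau h\cos\omega t}$ on $\mathbb R\times\mathbb R^3$, with $h$ constant and trace-free. The slices have shape operator $\mathsf B=-\frac12\tau\omega h\sin\omega t$. Thus
$$R=\operatorname{Ric}^{tt}=-|\mathsf B|^2,\qquad(\operatorname{Ric}^{ab})=-(\partial_t\mathsf B)\,e^{-\tau h\cos\omega t}.$$
The mean of $A''$ over a period, at $\tau=0$, is therefore
$$\frac{\omega^2}4\Big(4h^2+2|h|^2\,\partial_t\otimes\partial_t-\tfrac23|h|^2I\Big).$$
If $h$ has eigenvalues $1,1,-2$, with last eigenvector $e$, this equals $\omega^2(2\,\partial_t\otimes\partial_t+3\,e\otimes e)$. So for $u\in E$,
$$q_0''(u,u)=\varepsilon^{-2}\sum_\alpha\int\chi_\alpha^2|d\theta_\alpha|^2\big(2(\nu_\alpha u)^2+3(e_\alpha u)^2\big)+O(\varepsilon^{-1})\|u\|^2.$$
The $\nu_\alpha$ span, and $\|\nabla u\|_2^2\ge\frac5{11}\|u\|^2$ on $E$. This proves (4.2).

Taylor's formula now gives $S_\tau'\ge c\varepsilon^8$ and $S_\tau\ge S_0+c\varepsilon^{18}$ on $I_\varepsilon$. If $\lambda_1(N)\ge2$, then $S_0\ge0$, which proves the last assertion of the lemma.

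*Choice of $\tau$.* We average over $\tau$, as in Wegner's estimate for random operators. The ordered eigenvalues $s_1,\dots,s_J$ of $S_\tau$ increase at rate at least $c\varepsilon^8$. Hence $|s_i(\tau)|\ge c\varepsilon^8|\tau-\tau_i|$ for some $\tau_i\in I_\varepsilon$. Remove the intervals $|\tau-\tau_i|<|I_\varepsilon|/(4J)$ and average over what remains. By (4.1), this yields a $\tau$ with
$$\sum_i|s_i|^{-1}\le C_\varepsilon J\log(2+J)\le C_\varepsilon|N|^{1-c},$$
after decreasing $c$. In particular $\ker P_{g_\tau}=\mathbb R$.

Let $u_i$ be orthonormal eigenvectors of $S_\tau$. Block inversion gives
$$P_{g_\tau}^{-1}F=u^\perp+\sum_is_i^{-1}\Big(\int F\hat u_i\Big)\hat u_i,\qquad\|u^\perp\|\le C\|F\|_2.$$
The function $\Theta=\sum|s_i|^{-1}\hat u_i^2$ does not depend on the choice of eigenbasis, so it is invariant under deck transformations. Its total integral is at most $C_\varepsilon|N|^{1-c}$. Since the cover is normal, its integral over any ball of radius $\Lambda$ is at most $C_{\varepsilon,\Lambda}|N|^{-c}$.

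By Cauchy–Schwarz, the sum in the inversion formula is pointwise at most $\Theta^{1/2}\big(\int_{\operatorname{supp}F}\Theta\big)^{1/2}\|F\|_2$. The estimate follows. ∎

### 4.2 Every equilibrium has a mass excess

**Proposition 7.** Given $k$, there are closed four-manifolds $(N,g)$ of arbitrarily large volume, with $\ker P=\mathbb R$ and $Q\ge2$, that have the following property. For every $p\in N$, each equilibrium of $(g,G_g,G_g(\cdot,p))$ in $N\setminus\{p\}$ has $\mathcal L>0$.

*Proof.* Put
$$\Gamma(r)=-8\log t+4(t^2-1),\qquad t=\tanh(r/2).$$
In the ball model of $\mathbb H^4$ we have $t=|x|$. Conformal covariance therefore gives $P\Gamma=64\pi^2\delta_0$. Moreover $\Gamma'<0$, and $\Gamma$ and its derivatives are $O(e^{-2r})$ at infinity. Near zero, $\Gamma+8\log r$ is a smooth even function, and
$$\Gamma(r)+8\log r=\text{const}+\tfrac53r^2+O(r^4).\tag{4.3}$$

Let $\Gamma_j$ be $\Gamma$ cut off between radii $j-1$ and $j$. On a cover of sufficiently large injectivity radius, with metric $g_\tau$, set
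$$F_y=64\pi^2\delta_y-P\big[\Gamma_j(d(\cdot,y))\big].$$
For the hyperbolic metric, $\|F_y\|_2+\|F_y\|_3=O(e^{-j/2})$, since volume grows like $e^{3r}$. By (3.1) and dominated convergence in normal coordinates, we can choose $\varepsilon_j\to0$ so that these norms still tend to zero, uniformly in $y$, in $\tau\in I_{\varepsilon_j}$ and in the cover.

Next choose a sufficiently large cover $N_j$, and take the metric $g_j$ given by Lemma 6. The function $G_{g_j}(\cdot,y)-\Gamma_j(d(\cdot,y))$ equals $P^{-1}F_y$ plus a constant of size at most $C_j/|N_j|$. Lemma 6 and interior $W^{4,3}$ estimates give
$$\sup_y\big\|G_{g_j}(\cdot,y)-\Gamma_j(d(\cdot,y))\big\|_{C^2(N_j)}\to0.\tag{4.4}$$

Take any sequence of equilibria $(a_1,\dots,a_k)$ in $N_j$, and write $a_0=p$. By (4.3) and (4.4),
$$\sum_{0\le l\le k,\ l\ne i}\nabla\big[\Gamma_j(d(\cdot,a_l))\big](a_i)=o(1),\qquad 1\le i\le k.$$

We claim that all mutual distances between $a_0,\dots,a_k$ tend to infinity. Otherwise, pass to a subsequence on which the least distance is bounded. Take a pointed limit at a closest pair, rescaling by their distance if it tends to zero.

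We obtain a finite set of at least two points in $\mathbb H^4$ or $\mathbb R^4$. At each of them, except possibly the limit of $a_0$, a positive combination of the unit vectors pointing to the other points vanishes. But at either end of a diameter of the set, all these vectors make an acute angle with the diameter. One of the two ends is not the limit of $a_0$. This contradiction proves the claim.

The interactions between distinct points therefore tend to zero in $C^2$. By (4.3) and (4.4),
$$(\Delta U_i-\gamma R)(a_i)\to\tfrac{40}3+\tfrac29\cdot12=16\qquad\text{for every }i.$$
So for large $j$ every equilibrium has $\mathcal L>0$. Also $Q_{g_j}\to3$ uniformly. ∎

### 4.3 Conclusion of the proof

Take $(N,g)$ from Proposition 7 with $|N|>8\pi^2(k+1)$. Fix $p$ and write $r=d(p,\cdot)$. Let $\sigma_s$ be the probability density proportional to $\chi(r)s^4(s^2+r^2)^{-4}$, and put
$$V_s=64\pi^2P^{-1}\sigma_s.$$
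Then $V_s\to G_g(\cdot,p)$ in $C^2_{\rm loc}(N\setminus\{p\})$. In normal coordinates,
$$P\big(-4\log(s^2+r^2)\big)=384\,s^4(s^2+r^2)^{-4}+O\big((s+r)^{-2}\big).$$
After multiplication by $\chi$, the first term on the right has integral $64\pi^2+O(s^2)$. So $Z_s=V_s+4\chi\log(s^2+r^2)$ satisfies $PZ_s=O((s+r)^{-2})$. It is thus bounded in $W^{4,3/2}\subset C^1$, and it is $O(s^{-2/3})$ in $W^{4,3}\subset C^2$.

Lemma 3, with $\beta=1$, shows that $(g,G_g,V_s)$ is obstructed for small $s$. Furthermore,
$$Q_g-\frac{8\pi^2k}{|N|}+\frac18PV_s=Q_g-\frac{8\pi^2(k+1)}{|N|}+8\pi^2\sigma_s>0.$$
Proposition 5 now gives the required metric. Lemma 2, with $\Omega=N$, gives the assertion about nearby metrics. This proves Theorem A. ∎

**Remark.** If the covers satisfy $\lambda_1\ge2$, Lemmas 6 and 4 show that our examples also have $P\ge0$. Bergeron and Clozel [BC] derive this bound for congruence covers from Arthur's classification. With their result, the hypothesis $\kappa<8\pi^2$ in the theorem of Chang and Yang cannot be weakened to $\kappa\le8\pi^2$. Theorems A–C do not use [BC].

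## 5. Proof of Theorem B

### 5.1 An obstructed potential on the three-sphere

**Lemma 8.** For every $k$ there is a smooth function $V$ on the round $S^3\subset\mathbb R^4$ such that $(g_{S^3},-6\log|x-y|,V)$ is obstructed.

*Proof.* Use stereographic coordinates $z$ from a point $p$. The metric is $e^{2\omega}dz^2$, where $e^\omega=2/(1+|z|^2)$. For an integer $m\ge1$ put
$$W=\frac{3k^2}m\log(1+|z|^{2m}),\qquad V_0=W+3(k-1)\omega.$$
Let $r=d(p,\cdot)$ and $\beta=k^2-k+1$. Then $V_0+6\beta\log r$ is smooth near $p$. We apply Lemma 3 to
$$V_s=V_0+3\beta\chi(r)\log\frac{r^2}{s^2+r^2}.$$
It suffices to choose $m$ so that $\mathcal L>0$ at all equilibria of $V_0$.

Put $W_i=W-6\sum_{l\ne i}\log|z-a_l|$. The chordal distance is $|z-z'|e^{(\omega(z)+\omega(z'))/2}$, so
$$U_i=W_i-3\sum_{l\ne i}\omega(a_l)+\tfrac14d(\cdot,a_i)^2+O\big(d(\cdot,a_i)^4\big).$$
Equilibria are therefore characterized by $\nabla W_i(a_i)=0$. At an equilibrium, $\mathcal L$ is a positive multiple of the Euclidean expression
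$$\sum_ie^{2W_i(a_i)/3}\Big(\Delta W(a_i)-6\sum_{l\ne i}|a_i-a_l|^{-2}\Big).\tag{5.1}$$

For $k=1$ take $m=1$. The only equilibrium is $0$, and $\Delta W(0)>0$.

For $k\ge2$ put $t_i=|a_i|^{2m}/(1+|a_i|^{2m})$. The identity $\sum a_i\cdot\nabla W_i(a_i)=0$ gives
$$\sum_it_i=\frac{k-1}{2k}.$$
Thus all $t_i<1/2$, so all $|a_i|<1$, and some $t_i\ge1/(4k)$.

On the unit ball, $W$ and $\nabla W$ are bounded independently of $m$. The closest-pair argument of Proposition 7 then bounds the mutual distances below, independently of $m$. So the weights in (5.1) lie between fixed positive constants, and the negative terms are bounded. Finally,
$$\Delta W(a_i)=6k^2|a_i|^{-2}\big(2mt_i(1-t_i)+t_i\big)\ge6k^2m\,t_i.$$
Hence (5.1) is positive for large $m$. ∎

Fix this $V$, normalized to have mean zero.

### 5.2 Reduction to the boundary

Suppose that $(M^4,g)$ has boundary $S^3$, with product collar $dt^2+g_{S^3}$ for small $t\ge0$. Then $T_g=0$, and $P^3u=\frac12\partial_t^3u$ when $\partial_tu=0$ on the boundary. We call $\partial_tu=\partial_t^3u=0$ the *Neumann conditions*.

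Assume that $\ker P=\mathbb R$, and let $\mathcal Q$ be smooth with $\int\mathcal Q=4\pi^2k$. For $y\in S^3$ let $v_y$ solve
$$Pv_y=-\tfrac2k\mathcal Q\ \text{ in }M,\qquad\partial_tv_y=0,\quad\partial_t^3v_y=8\pi^2\delta_y\ \text{ on }S^3.$$
Normalize it so that $v_y+2\log|\cdot-y|$ has mean zero on $S^3$. Define
$$\mathcal D(g,\mathcal Q)=\big(g_{S^3},\,3v_y(x),\,0\big).$$

Suppose that $\kappa=4\pi^2k$ and that $e^{2u}g$ solves (T). Then $Pu=-2Q_g$, $\partial_tu=0$ and $\partial_t^3u=8\pi^2\mu$, where $\mu$ is the multiple of $e^{3u}dv_{S^3}$ with mass $k$. Hence $u-\int v_y\,d\mu(y)$ is constant, and $\mu$ solves $\mathcal D(g,Q_g)$. It therefore suffices to make this datum obstructed.

### 5.3 The manifold

Proposition 7 provides closed manifolds $N$ with $\ker P=\mathbb R$ and arbitrarily large $\kappa(N)$. Interpolate the metric to the Euclidean one in a tiny normal coordinate ball. The curvature stays bounded as the ball shrinks, so $q$ and $\kappa$ converge to their original values. After scaling, we may therefore assume that $N$ contains a Euclidean ball $B_3$.

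Change the metric conformally in $B_3\setminus\{0\}$ so that it equals $|x|^{-2}dx^2$ on $0<|x|\le2$. Call the new metric $g$, and put $M_\delta=N\setminus B_\delta$. This manifold has a product collar with coordinate $t=\log(|x|/\delta)$, and $Q=0$ on the collar. By (3.1), $\kappa(M_\delta)=\kappa(N)-4\pi^2$.

**Lemma 9.** For small $\delta$, $\ker P=\mathbb R$ on $M_\delta$. If $u$ satisfies the Neumann conditions and $F=Pu$ vanishes on $\{|x|\le1\}$, then $u|_{\partial M_\delta}$ is within $C\delta\|F\|_2$ of a constant in $C^2(S^3)$.

*Proof.* By conformal covariance, $u$ is Euclidean biharmonic on $\delta\le|x|\le1$. By the Neumann conditions, its spherical harmonic components of degree $l$ are combinations of $\cosh lt$ and $\cosh(l+2)t$. Thus
$$u=\psi+\psi^*,\qquad\psi^*(x)=\psi(\delta^2x/|x|^2),$$
with $\psi$ biharmonic in $B_1$. Subtract a constant so that $\psi(0)=0$.

Let $\chi$ equal one on $B_{1/2}$ and be supported in $B_{3/4}$. Then $\tilde u=u-\chi\psi^*$ extends smoothly to $N$, and it equals $\psi$ on $B_{1/2}$. Put $\Xi=\|\nabla\psi\|_{C^4(B_{1/4})}$. Invertibility of $P_N$ modulo constants and interior estimates give
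$$\Xi\le C\|P_N\tilde u\|_2\le C\|F\|_2+C\delta^2\,\Xi.$$
So $\Xi\le C\|F\|_2$ for small $\delta$. The boundary value of $u$ at $y\in S^3$ is $2\psi(\delta y)$, which proves the estimate. If $F=0$, then $\psi=0$ and $P_N\tilde u=0$, so $u$ is constant. ∎

### 5.4 Realizing the potential

Choose $\xi(t)$ equal to one near $0$ and supported in $[0,1)$. Choose $\eta(t)\ge0$ equal to one on $[0,1]$ and supported in $[0,2)$. On the collar put
$$f=\tfrac16P(\xi V)+\Lambda\eta^2,$$
where $\Lambda$ is determined by $\int f=\kappa(N)-4\pi^2(k+1)$. Fix $N$ with $\kappa(N)$ so large that $f>0$ for $0\le t\le1$. Then $f$ is the square of a smooth function, and $\int(Q_g-f)=4\pi^2k$.

We now compute $\mathcal D(g,Q_g-f)$. On functions of $t$, we have $P=\partial_t^4-4\partial_t^2$. Let $\zeta(t)$ solve $P\zeta=2\Lambda\eta^2$ with the Neumann conditions and with linear growth. After adding a constant,
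$$\zeta=c_1\log|x|+c_2\delta^2|x|^{-2}\qquad\text{for }t\ge2,$$
where $c_1,c_2$ do not depend on $\delta$.

Let $\chi$ equal one on $B_1$ and be supported in $B_2$. Define
$$v_y^0=\chi\cdot\Big(-2\log|x-\delta y|+\log|x|+\frac{\xi V}{3k}+\frac\zeta k\Big).$$
The function $-2\log|x-\delta y|+\log|x|$ is invariant under inversion in $\partial B_\delta$. Its Euclidean bi-Laplacian away from $0$ is $16\pi^2$ times the Dirac mass at $\delta y$. So $v_y^0$ satisfies the same boundary conditions as $v_y$.

Moreover, $P(v_y-v_y^0)$ vanishes on $\{|x|\le1\}$ and is bounded independently of $\delta$ and $y$. Lemma 9 gives
$$3v_y(x)=-6\log|x-y|+V(x)/k+O(\delta)\qquad\text{on }S^3,$$
with the error measured in $C^2$, uniformly in $y$. Moving $V/k$ from the kernel to the potential changes neither (2.1) nor the functions $U_i$. By Lemmas 8 and 2, $\mathcal D(g,Q_g-f)$ is obstructed for small $\delta$. Fix such a $\delta$.

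Choose a smooth $b$ vanishing near the boundary, with $\int b^2=\int f$ and with $b^2$ close to $f$ in $L^3$. Replacing $f$ by $b^2$ changes $v_y$ by a function that is independent of $y$ and small in $W^{4,3}\subset C^2$. So $\mathcal D(g,Q_g-b^2)$ is obstructed.

Let $g_\varepsilon$ be given by Lemma 4(a). For small $\varepsilon$ it has $\ker P=\mathbb R$ and $\kappa=4\pi^2k$. Let $v_y^\varepsilon$ be the functions defining $\mathcal D(g_\varepsilon,Q_{g_\varepsilon})$.

From $v_y^\varepsilon$ and $v_y$ subtract a common singular part supported in a collar where $b=0$. The remainders solve Neumann problems whose forms and right-hand sides converge, by Lemma 4(a). Thus $v_y^\varepsilon-v_y\to0$ in $H^2$, uniformly in $y$. Near the boundary this difference solves a fixed homogeneous elliptic problem, so it tends to zero smoothly there.

By Lemma 2, $\mathcal D(g_\varepsilon,Q_{g_\varepsilon})$ is obstructed for small $\varepsilon$. This proves Theorem B. ∎

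## 6. Proof of Theorem C

For $\phi\in\ker P$, the integral $\int Q\phi\,dv$ is conformally invariant. This is the obstruction studied in [Go]. It suffices to produce two positive functions in $\ker P$ for which this integral has opposite signs.

Let $\Sigma_1$ be a hyperbolic surface of large genus whose first positive eigenvalue $\lambda_1$ is simple and less than $1/2$. Such a surface is obtained by pinching one separating geodesic [SWY]. Let $\Sigma_2$ be the Bolza surface, whose first positive eigenvalue exceeds $3$ [Je].

Let $g_\varsigma$ be the product metric on $\Sigma_1\times\Sigma_2$ with curvatures $-1$ and $-\varsigma$. If $\lambda$ and $\lambda'$ run through the eigenvalues of the two factors, the eigenvalues of $P$ are
$$(\lambda+\lambda')^2+\tfrac23(1-2\varsigma)\lambda+\tfrac23(\varsigma-2)\lambda'.$$
At $\varsigma_0=\frac12+\frac34\lambda_1$ we therefore have $P\ge0$. Its kernel is spanned by $1$ and the first eigenfunction of $\Sigma_1$. For $\varsigma$ near $\varsigma_0$, the lowest eigenvalue of $P$ on mean-zero functions is $\frac43\lambda_1(\varsigma_0-\varsigma)$, and it is simple.

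At $\varsigma_0$ we have $Q=\frac16(4\varsigma_0-1-\varsigma_0^2)\ge\frac18$. Choose the genus so large that $\kappa_0:=\kappa(g_{\varsigma_0})>6|\kappa|$.

Take $\phi\in\ker P$ with range $[0,1]$. Replacing it by $1-\phi$ if necessary, assume that $\int Q\phi\ge\kappa_0/2$. Choose $b$ supported so close to a zero of $\phi$ that
$$\int b^2=\kappa_0-\kappa,\qquad\int(Q-b^2)\phi\ge\kappa_0/3>2|\kappa|.$$

Apply the construction of $g_{\varepsilon,t}$ in Lemma 4 to $g_\varsigma$, choosing the tensors (3.2) continuously in $\varsigma$. Consider two continuous functions of $(\varsigma,t)$: the lowest eigenvalue of $P$ on mean-zero functions, and the total Q-curvature minus $\kappa$. As $\varepsilon\to0$, they converge uniformly near $(\varsigma_0,1)$ to
$$\tfrac43\lambda_1(\varsigma_0-\varsigma)\qquad\text{and}\qquad\kappa(g_\varsigma)-t^2\!\int b^2\,dv_{g_\varsigma}-\kappa.$$
This limiting map has a nondegenerate zero at $(\varsigma_0,1)$. By Brouwer degree, the two functions have a common zero $(\varsigma_\varepsilon,t_\varepsilon)\to(\varsigma_0,1)$.

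The resulting metrics have total Q-curvature $\kappa$ and two-dimensional Paneitz kernel. By norm convergence of the forms, this kernel contains functions $\phi_\varepsilon$ that converge to $\phi$ in $H^2$. By (3.3), they also converge uniformly.

For small $\varepsilon$, Lemma 4(a) gives $\int Q_\varepsilon\phi_\varepsilon>2|\kappa|$. The kernel elements $1+\phi_\varepsilon$ and $2-\phi_\varepsilon$ are positive, and
$$\int Q_\varepsilon(1+\phi_\varepsilon)>0>\int Q_\varepsilon(2-\phi_\varepsilon).$$
Both inequalities persist throughout the conformal class. Hence the Q-curvature of every conformal metric changes sign. ∎
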